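# Positive Tanaka–Webster scalar curvature, Stein fillings and the fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed strictly pseudoconvex CR manifold of dimension $2n+1\ge5$ with positive CR Yamabe constant. We prove that its Stein filling has a small modification with log terminal singularities. It follows that the rational cohomology of $\pi_1(M)$ pulls back to zero in degrees above $n+1$, and that the universal cover has macroscopic dimension at most $\max\{n+1,2n-2\}$. Both bounds are sharp. We also show that an aspherical, or more generally rationally essential, closed pseudohermitian manifold of dimension at least five with nonnegative scalar curvature is a quotient of the Heisenberg group. No condition is imposed on spin structures, sphericity, Chern classes or the fundamental group.

## 1. Introduction and statement of the results

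In this paper CR manifolds are connected, integrable and strictly pseudoconvex. On a closed CR manifold $(M,J)$ of dimension $2n+1$, each contact form $\theta$ has a Tanaka–Webster scalar curvature $W$ and a volume form $dV_\theta=\theta\wedge(d\theta)^n$ (see the Appendix for conventions). The CR Yamabe constant is
$$\mathcal Y(M,J)=\inf_\theta\frac{\int_MW\,dV_\theta}{\left(\int_MdV_\theta\right)^{n/(n+1)}}.\tag{1.1}$$
It is positive exactly when some contact form has $W>0$. Our aim is to find out what this condition forces on $M$. We first recall the background.

The positive case is the hard case of the CR Yamabe problem of Jerison and Lee [JL1, JL2]. For spherical manifolds it calls for a positive mass theorem. This was proved by Cheng, Chiu and Yang [CCY] for $n\ge3$, and by Cheng and Chiu [CC] for spin manifolds with $n=2$; see the survey [Ch]. The paper [CC] also constructs many 5-manifolds with $\mathcal Y>0$, and one would like to know which manifolds can occur. The sign of $\mathcal Y$ has been studied for spherical structures [CCY], in dimension three [CY], and on circle bundles and Sasakian manifolds [ST, LLS]. A related Kähler result is that positive total scalar curvature makes a projective manifold uniruled [HW].

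In Riemannian geometry, two central questions of this kind are whether an aspherical manifold can have positive scalar curvature, and Gromov's conjecture on macroscopic dimension [Gr]. See [CL] for low dimensions and the recent preprints [OA1, OA2] for all dimensions. These results do not apply to $W$, because the torsion enters the scalar curvature of the Webster metric with the unfavorable sign. The spinor method meets a different obstacle, the derivative along the Reeb field in the Weitzenböck formula of [CC].

We work instead on the normal Stein space $X$ bounded by $M$, called its Stein filling. A *small klt modification* of $X$ is a projective morphism $X'\to X$ with three properties: it is an isomorphism over $X_{\rm reg}$, its exceptional set has complex codimension at least two, and $X'$ has Kawamata log terminal (klt) singularities.

**Theorem 1.1.** *Let $(M,J)$ be a closed CR manifold of dimension $2n+1\ge5$ with $\mathcal Y(M,J)\ge0$. Then at least one of the following holds.*

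(a) *The Stein filling of $M$ has a small klt modification.*

(b) *$\mathcal Y(M,J)=0$, and some contact form has zero torsion and zero pseudohermitian Ricci curvature.*

The filling itself need not be klt, or even $\mathbb Q$-Gorenstein (Example 2).

The universal cover $\tilde M$, with a lifted Riemannian metric, has *macroscopic dimension* at most $d$ if it maps continuously to a $d$-dimensional simplicial complex with fibers of uniformly bounded diameter.

**Theorem 1.2.** *Let $(M,J)$ be a closed CR manifold of dimension $2n+1\ge5$. Suppose that $\mathcal Y(M,J)>0$, or more generally that* (a) *holds. Then:*

(1) *the map $H^k(\pi_1(M);\mathbb Q)\to H^k(M;\mathbb Q)$ is zero for all $k\ge n+2$;*

(2) *$\tilde M$ has macroscopic dimension at most $\max\{n+1,2n-2\}$.*

Part (1) starts at about half the dimension, so it is much stronger than its Riemannian counterpart.

Call $M$ *rationally essential* if its fundamental class has nonzero image in $H_{2n+1}(\pi_1(M);\mathbb Q)$. This holds if $M$ is aspherical, or maps with nonzero degree to a closed aspherical manifold.

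**Corollary 1.3.** *Let $(M,J,\theta)$ be a closed, rationally essential pseudohermitian manifold of dimension $2n+1\ge5$ with $W\ge0$. Then its universal cover is isomorphic to the Heisenberg group $(H_n,\mathring J,\mathring\theta)$. In particular, no closed aspherical CR manifold of dimension at least five has $\mathcal Y>0$.*

As an illustration, we combine this with Lohkamp's reduction [Lo] to recover the positive mass theorem of [CCY, CC] for closed manifolds, without the spin condition.

**Corollary 1.4.** *Let $(M,J)$ be a closed CR manifold of dimension at least five with $\mathcal Y(M,J)>0$, and suppose that it is spherical near a point $p$. Then the p-mass of the blow-up at $p$ is positive, unless $M$ is the standard CR sphere. Consequently the infimum* (1.1) *is attained on every closed CR manifold of dimension at least five.*

The proof of Theorem 1.1 starts from a Bochner-type inequality (Proposition 2.2). In its simplest form, it says that if $\rho$ is a defining function and $dd^c\rho$ is a Kähler metric of nonpositive Ricci curvature, then $\theta=d^c\rho$ satisfies
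$$\int_MW\,dV_\theta\le n(n+1)\int_M|\partial\rho|^{-2}dV_\theta.\tag{1.2}$$
A pluricanonical form on $X_{\rm reg}$ defines a volume form of nonpositive Ricci curvature. If that volume form is close to being nonintegrable, a Monge–Ampère equation produces a contact form of definite volume for which the right side of (1.2), with its error terms, is small. So $\mathcal Y>0$ bounds the poles of all pluricanonical forms uniformly. The minimal model program [BCHM] then contracts every exceptional divisor. Theorem 1.2 follows with the help of Braun's theorem on fundamental groups of klt singularities [Br].

In Section 6 we show that both bounds of Theorem 1.2 are attained for every $n\ge2$, and that Corollary 1.3 fails in dimension three. We do not treat the converse problem of constructing positive curvature from a given filling. The results quoted as (Q1)–(Q9) are stated in the Appendix.

## 2. Total curvature of the boundary of a Stein space

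### 2.1. The resolution

Let $X=\{\rho_0\le0\}\subset X^+$ be the Stein filling, as in (Q1). If $X$ is smooth then (a) holds, so we assume here that it is singular. Its singular germs are algebraic [Ar]. Blowing up over them gives a resolution $\pi:Y\to X$ whose reduced exceptional divisor $E=\sum E_i$ has simple normal crossings. Thus $Y$ is a compact complex manifold with boundary $M$. There are integers $b_i\ge1$ such that $-\sum b_iE_i$ is $\pi$-ample.

Let $s_i$ be the canonical section of $\mathcal O(E_i)$. Choose Hermitian metrics so that:

- the functions $\ell_i=\log|s_i|^2$ are nonpositive and vanish near $M$;
- the smooth extension of $dd^c\sum b_i\ell_i$ across $E$ is positive near $E$.

For a large constant $C$, put
$$\ell=\sum\ell_i,\qquad \phi=\sum b_i\ell_i+C\rho_0 .$$
Then $dd^c\phi$ extends from $Y\setminus E$ to a Kähler form $\omega_0$ on $Y$. Likewise $-dd^c\ell$ extends to a smooth closed form $\sigma$. Put $\theta_0=d^c\phi|_M$ and $V_0=\int_MdV_{\theta_0}$.

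**Definition 2.1.** A function $\rho=\eta\phi+u$ is *admissible* if $0<\eta\le1$, $u\in C^\infty(Y)$, $u|_M=0$, and $\omega:=\eta\omega_0+dd^cu$ is positive on $Y$.

Such a $\rho$ is plurisubharmonic and negative in the interior. By the Hopf lemma, $d\rho=a\,d\phi$ along $M$ with $a>0$. Hence $\theta:=d^c\rho|_M=a\theta_0$ is a contact form. For every smooth closed $2n$-form $\gamma$ on $Y$, the Poincaré–Lelong formula gives
$$\int_M\theta\wedge\gamma=\int_Y\omega\wedge\gamma+2\pi\eta\sum b_i\int_{E_i}\gamma.\tag{2.1}$$

### 2.2. A Bochner-type inequality

**Proposition 2.2.** *Let $\rho$ be admissible and $w=|\partial\rho|^2_\omega$. Suppose that $\operatorname{Ric}(\omega)\le\beta$, where $\beta\ge0$ is a bounded measurable $(1,1)$-form. Then*
$$\frac1n\int_MW\,dV_\theta\le\int_Y\beta\wedge\omega^n+(n+1)\int_M\frac{dV_\theta}{w}+c_0\eta^n,\tag{2.2}$$
*where $c_0$ depends only on $Y$ and $\phi$.*

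*Proof.* On $Y\setminus E$ put $D=w-\rho>0$. Fefferman's determinant is $\mathcal J(\rho)=\det(\rho_{i\bar j})\,D$. So the Li–Luk formula (Q2) gives
$$\frac1n\int_MW\,dV_\theta=\int_M\Theta\wedge\theta\wedge\omega^{n-1}+(n+1)\int_M\frac{dV_\theta}w,\qquad \Theta:=\operatorname{Ric}(\omega)-dd^c\log D.\tag{2.3}$$

We use covariant derivatives of $\omega$ and write $\Delta=\operatorname{tr}_\omega dd^c$. Since $\rho_{i\bar j}$ is the metric,
$$D_k=\rho_{ik}\rho^i,\qquad \Delta D=|\rho_{ik}|^2+R_{i\bar j}\rho^i\rho^{\bar j}.$$
We have $|\partial D|^2\le w|\rho_{ik}|^2\le D|\rho_{ik}|^2$. Therefore
$$\Delta\log D\ge\operatorname{Ric}(V,\bar V),\qquad V^i:=\rho^i/\sqrt D,\quad|V|\le1.\tag{2.4}$$

The function $f=\log D+\ell$ is bounded above, because $D\le Ce^{-\ell}$. Off $E$ it satisfies
$$\Delta f\ge\operatorname{Ric}(V,\bar V)-\operatorname{tr}_\omega\sigma,$$
and the right side is bounded. Since $E$ is polar, the removable singularity theorem for subharmonic functions extends this inequality across $E$ in the sense of distributions. Integrating, we get
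$$\int_Md^cf\wedge\omega^n\ge\frac1{n+1}\int_Y\operatorname{Ric}(V,\bar V)\,\omega^{n+1}-\int_Y\sigma\wedge\omega^n.\tag{2.5}$$

Now $\Theta=\operatorname{Ric}(\omega)-\sigma-dd^cf$. Stokes' theorem on $M$ gives
$$\int_Mdd^cf\wedge\theta\wedge\omega^{n-1}=\int_Md^cf\wedge\omega^n.$$
Apply (2.1) to $\gamma=(\operatorname{Ric}(\omega)-\sigma)\wedge\omega^{n-1}$. The integrals over the $E_i$ depend only on cohomology classes, so the last term of (2.1) equals $c_0\eta^n$. With (2.5) we obtain
$$\int_M\Theta\wedge\theta\wedge\omega^{n-1}\le\frac1{n+1}\int_Y\big(\operatorname{tr}_\omega\operatorname{Ric}-\operatorname{Ric}(V,\bar V)\big)\omega^{n+1}+c_0\eta^n.$$
The integrand is the contraction of $\operatorname{Ric}$ with $I-V\otimes\bar V$, which lies between $0$ and $I$. It is therefore at most $\operatorname{tr}_\omega\beta$. Substituting in (2.3) gives (2.2). ∎

The proposition plays the role that convexity of the K-energy [BB] plays in Kähler geometry, but it needs no circle symmetry.

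## 3. Proof of Theorem 1.1

### 3.1. Poles of pluricanonical forms

A nonzero holomorphic $m$-canonical form $\zeta$ on a punctured neighborhood of the singular point $\pi(E_i)$ is meromorphic along $E$. Put
$$\operatorname{ld}_i(\zeta)=1+\tfrac1m\operatorname{ord}_{E_i}\zeta.$$

**Proposition 3.1.** *If $\mathcal Y(M,J)>0$, there is $\delta_0>0$ such that*
$$\operatorname{ld}_i(\zeta)\ge\delta_0\quad\text{for all } i,\text{ all } m\ge1\text{ and all }\zeta.\tag{3.1}$$

Fix $m$. By Cartan's Theorem A, finitely many global sections $\zeta_1,\dots,\zeta_N$ generate the reflexive sheaf $\mathcal O(mK_{X^+})$ over $X$. It suffices to prove (3.1) for these sections. For $t\ge0$ put
$$\mu=e^{t\phi}\Big(\sum_\nu|\zeta_\nu|^2\Big)^{1/m},\qquad \delta(t)=\min_{i,\nu}\big(\operatorname{ld}_i(\zeta_\nu)+tb_i\big).$$
Then $\mu$ is a smooth positive volume form on $Y\setminus E$, and $\operatorname{Ric}(\mu)\le0$.

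**Lemma 3.2.** *There is $\delta_0\in(0,1]$, independent of $m$ and $t$, such that $\delta(t)\notin(0,\delta_0)$.*

The function $\delta(t)$ is continuous and tends to $+\infty$. So the lemma gives $\delta(0)\ge\delta_0$, which proves Proposition 3.1.

*Proof of Lemma 3.2.* Suppose that $\delta=\delta(t)\in(0,1]$. Below, $c$ and $C$ are positive constants which may depend on $\mu$, but not on the parameters $\varepsilon,j,k$. The constants $C_0$, $C_1$ and $a_0$ depend only on $Y$ and $\phi$.

*Step 1. Smoothing the volume form.* Write $\mu=e^{\chi-\ell}\omega_0^{n+1}$. Off $E$ we have
$$\chi\le\delta\ell+C,\qquad dd^c\chi\ge\operatorname{Ric}(\omega_0)-\sigma.$$
Fix a smooth convex function $\kappa$ with $\kappa(x)=x$ for $x\ge0$ and $\kappa(x)=-1$ for $x\le-2$. For a function $f$, write $f_{[j]}=\kappa(f+j)-j$. For large $j$ set
$$\mu_j=e^{\chi_{[j]}-\ell_{[j]}}\omega_0^{n+1},\qquad U_j=\{\min(\chi,\ell)\le-j\},\qquad\sigma_j=\sigma+dd^c\ell_{[j]}.$$
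The sets $U_j$ shrink to $E$. The form $\mu_j$ is smooth and positive on $Y$, and equals $\mu$ off $U_j$. Considering separately the sets $\{\chi\ge-j\}$ and $\{\chi<-j\}$, we get
$$\mu_j\le\mu+e\,\omega_0^{n+1}\le Ce^{(\delta-1)\ell}\omega_0^{n+1}.\tag{3.2}$$

The form $\sigma_j$ is supported in $U_j$, and $\sigma_j\ge-C\omega_0$. In the identity
$$\operatorname{Ric}(\mu_j)=\big(\operatorname{Ric}(\omega_0)-\sigma-dd^c\chi_{[j]}\big)+\sigma_j,$$
the bracket is at most $C\omega_0$ everywhere and is nonpositive off $U_j$. Hence
$$\operatorname{Ric}(\mu_j)\le\beta_j:=C\,1_{U_j}\omega_0+\sigma_j,\qquad\beta_j\ge0.\tag{3.3}$$

*Step 2. The Monge–Ampère equation.* Put $\eta=1/j$. For $\varepsilon>0$ and $k\ge1$, solve
$$(\eta\omega_0+dd^cu)^{n+1}=\varepsilon\,e^{2\delta(u-\phi_{[k]})}\mu_j,\qquad u|_M=0.\tag{3.4}$$
A large multiple of $\rho_0$ is a subsolution. Indeed, near $M$ the left side is then large, and away from $M$ the right side is small. By (Q3) there is a solution for which $\rho=\eta\phi+u$ is admissible.

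We now construct a barrier. Let $\psi=\phi+c\sum(e^{\delta\ell_i/2}-1)$. For small $c$, off $E$,
$$dd^c\psi\ge\tfrac12\omega_0+\tfrac{c\delta^2}{4}\sum e^{\delta\ell_i/2}\,d\ell_i\wedge d^c\ell_i.$$
Since $E$ has normal crossings, this gives $(dd^c\psi)^{n+1}\ge c\,e^{(\delta/2-1)\ell}\omega_0^{n+1}$.

Let $\alpha=\delta/(2(n+1)\max b_i)$ and $v=C(e^{\alpha\psi}-1)$. Then $v$ is bounded and nonpositive, and vanishes on $M$. Also $dd^cv\ge C\alpha e^{\alpha\psi}dd^c\psi$ and $e^{(n+1)\alpha\psi}\ge c\,e^{\delta\ell/2}$. By (3.2) we can choose $C$ so that $(dd^cv)^{n+1}\ge\mu_j$ off $E$ for all $j$.

We claim that
$$\phi_{[k]}+\varepsilon^{1/(n+1)}v\le u\le C.\tag{3.5}$$
The upper bound follows from $\operatorname{tr}_{\omega_0}dd^cu\ge-(n+1)$. For the lower bound, let $\varepsilon'>0$ and consider
$$u-\phi_{[k]}-\varepsilon^{1/(n+1)}v-\varepsilon'\phi.$$
This function vanishes on $M$ and tends to $+\infty$ at $E$. At an interior minimum we have $dd^cu\ge\varepsilon^{1/(n+1)}dd^cv$, so (3.4) gives $u\ge\phi_{[k]}$ there. Thus the minimum is nonnegative. Letting $\varepsilon'\to0$ proves (3.5).

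Near $M$, (3.5) gives $0\ge\rho\ge2\phi+\varepsilon^{1/(n+1)}v$. So for small $\varepsilon$, using (2.1),
$$a\le3,\qquad\int_Y\omega^{n+1}\le\int_MdV_\theta\le3^{n+1}V_0.\tag{3.6}$$

*Step 3. A lower bound for the contact form.* We show that there is $a_0>0$ such that, for each small $\varepsilon$, we have $a\ge a_0$ once $j$ and $k$ are large.

Let $a_*=\min_Ma$. The function $\rho$ is $\omega_0$-subharmonic and vanishes on $M$. Hence $-\rho$ is the Green potential of a positive measure $\nu$. The Poisson kernel at $y$ is bounded below by a fixed multiple of $\operatorname{dist}(y,M)$. The integral of the Green function with pole at $y$ is bounded above by such a multiple. Integrating both bounds against $\nu$ gives
$$\|\rho\|_{L^1(Y,\omega_0)}\le C_0a_*.\tag{3.7}$$

For each $E_i$, fix a closed unit coordinate polydisc, independent of $\mu$, with coordinates $(y,z)\in\mathbb C\times\mathbb C^n$ in which $E=E_i=\{y=0\}$. The mean $h(s)$ of $\rho$ over $\{|y|=s\}$ is nonpositive, increasing, and convex in $\log s$. Convexity gives
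$$h(s)\ge\frac{|h(1/2)|}{\log2}\,\log s\qquad(s\le\tfrac12).$$
Monotonicity bounds $|h(1/2)|$ by a fixed multiple of $\|\rho\|_{L^1}$. By (3.7), for $s\le1/4$ the mean of $\rho$ over $\Omega_s=\{s<|y|<2s\}$ is at least $C_1a_*\log s$.

Choose $i$ realizing the minimum in the definition of $\delta$. On its polydisc, the density of $\mu$ is at least $c|y|^{2\delta-2}|g|^{2/m}$, where $g$ is holomorphic and $g(0,\cdot)\not\equiv0$. The mean of $\log|g|$ over $\Omega_s$ is at least its mean over $\{y=0\}$, which is finite. Moreover $u\ge\rho$, and $e^{-2\delta\phi}\ge cs^{-4\delta}$ on $\Omega_s$.

Suppose $j$ and $k$ are so large that $\mu_j=\mu$ and $\phi_{[k]}=\phi$ on $\Omega_s$. Then (3.4), (3.6) and Jensen's inequality give
$$3^{n+1}V_0\ge\varepsilon\int_{\Omega_s}e^{2\delta(\rho-\phi)}\mu\ge c\,\varepsilon\,s^{-2\delta(1-C_1a_*)},$$
with $c$ independent of $s$. Choose $s$ with $c\varepsilon s^{-\delta}>3^{n+1}V_0$. It follows that $a_*\ge a_0:=1/(2C_1)$.

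*Step 4. Conclusion.* By (3.3) and (3.4),
$$\operatorname{Ric}(\omega)\le\beta:=2\delta(\eta\omega_0+dd^c\phi_{[k]})+\beta_j,\qquad\beta\ge0.$$
By Stokes' theorem, (2.1) applied to $\phi$, and (3.6),
$$\int_Y(\eta\omega_0+dd^c\phi_{[k]})\wedge\omega^n\le(1+\eta)\int_M\theta_0\wedge(d\theta)^n\le(1+\eta)3^nV_0.$$
The function $\ell-\ell_{[j]}$ has compact support, and $dd^c(\ell-\ell_{[j]})=2\pi[E]-\sigma_j$. Hence
$$\int_Y\sigma_j\wedge\omega^n=2\pi\eta^n\int_E\omega_0^n.$$
At points of $M$ we have
$$(n+1)\,d\rho\wedge d^c\rho\wedge\omega^n=w\,\omega^{n+1}=\varepsilon w\mu.$$
Since $d\rho=a\,d\phi$ and $a\ge a_0$, this gives $\int_Mw^{-1}dV_\theta\le C\varepsilon$.

Finally, $\int_MdV_\theta\ge a_0^{n+1}V_0$. So (1.1) and (2.2) yield
$$\frac1n\mathcal Y(M,J)\,a_0^nV_0^{n/(n+1)}\le2\delta(1+\eta)3^nV_0+C\int_{U_j}\omega_0\wedge\omega^n+C\eta^n+C\varepsilon.\tag{3.8}$$

Fix $\varepsilon$, then a large $k$, and let $j\to\infty$. By (3.5), the local potentials of $\omega$ are bounded independently of $j$. By (Q4), the integral of $|\phi|\,\omega_0\wedge\omega^n$ over a fixed neighborhood of $E$ is bounded independently of $j$. Since $\inf_{U_j}|\phi|\to\infty$, the integral in (3.8) tends to zero. Now let $\varepsilon\to0$. We get
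$$\delta\ge\frac{a_0^n\,\mathcal Y(M,J)}{2n\,3^n\,V_0^{1/(n+1)}}.$$
The right side is positive and independent of $\mu$. ∎

### 3.2. The case $\mathcal Y>0$

By Proposition 3.1, this case follows from the next lemma.

**Lemma 3.3.** *If* (3.1) *holds for some $\delta_0>0$, then $X$ has a small klt modification.*

*Proof.* The assertion is local at each singular point $x$. So we may take $X$ to be affine algebraic, with $x$ as its only singular point. Fix a rational $\delta$ with $0<\delta<\min(\delta_0,1)$. The pair $(Y,(1-\delta)E)$ is klt. Let $(X',(1-\delta)E')$ be its log canonical model over $X$, given by (Q5). The map $X'\to X$ is an isomorphism away from $x$, and its exceptional divisors are the components of $E'$.

Suppose that some $E_i$ survives as a component $E_i'$. For large divisible $m$, the divisor $m(K_{X'}+(1-\delta)E')$ has a section that does not vanish along $E_i'$. This section is an $m$-canonical form on $X\setminus\{x\}$ with $\operatorname{ld}_i=\delta$, contrary to (3.1). Hence $E'=0$. So $X'\to X$ is small and $X'$ is klt. ∎

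### 3.3. The case $\mathcal Y=0$

We adapt the Riemannian method of deforming a scalar-flat metric along its Ricci tensor. Here the deformation has to be integrable, and we obtain it by moving $M$ inside $X^+$.

**Lemma 3.4.** *For each real $f\in C^\infty(M)$ there is a smooth family of CR structures $J_t$ on the contact bundle $\xi$, with $J_0=J$, having the following properties. We have $J_t=J$ off $\operatorname{supp}f$. The Stein filling of $J_t$ has the same singular germs as $X$. With $\theta$ fixed,*
$$\int_M\dot W\,dV_\theta=2n\int_Mf|A|^2dV_\theta+O\Big(\int_M|A|\,|\nabla_b^2f|\,dV_\theta\Big),\tag{3.9}$$
*where $A$ is the torsion and the implied constant depends only on $n$.*

*Proof.* Let $V_f$ be the contact vector field with $\theta(V_f)=f$, and let $\mathbb J$ be the complex structure of $X^+_{\rm reg}$. Extend $\mathbb JV_f$ to a vector field supported near $M$, with flow $\Phi_t$. For small $t$, the hypersurface $\Phi_t(M)$ bounds a Stein domain with the same singular points. Pull its CR structure back to $M$.

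A $(1,0)$-field $Z_t$ of this structure annihilates $\bar z\circ\Phi_t$ for every local holomorphic function $z$. On $M$ we have $\bar z\circ\Phi_t=\bar z-itV_f\bar z+O(t^2)$. Therefore
$$\dot Z\equiv i[Z,V_f]\pmod{T^{1,0}M}.$$
This vector is horizontal, so the contact bundle is unchanged to first order. Gray's theorem carries the contact bundle back to $\xi$ by an isotopy that has zero initial velocity and is the identity off $\operatorname{supp}f$. This defines $J_t$.

The $(0,1)$-part of $[Z_\alpha,V_f]$ is $fA^{\bar\gamma}{}_\alpha Z_{\bar\gamma}$ plus a term linear in $\nabla_b^2f$. Also $\dot JZ=(i-J)\dot Z$. Thus $\dot J=2\mathcal E$ with
$$\mathcal E_{\alpha\gamma}=-fA_{\alpha\gamma}+O(|\nabla_b^2f|).$$
Now apply (7.1). ∎

Suppose that $\mathcal Y(M,J)=0$, and choose $\theta$ with $W=0$.

*Assume first that $A\not\equiv0$.* Take $f=1$. By (3.9), the mean $c$ of $\dot W$ is positive. Solve $(2+\frac2n)\Delta_bv=c-\dot W$. The CR invariant sublaplacian of $(J_t,\theta)$ sends $1+tv$ to $tc+O(t^2)$. Hence $\mathcal Y(M,J_t)>0$ for small $t>0$. Section 3.2 gives (a) for $J_t$, and therefore for $J$.

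*Assume next that $A\equiv0$ but that the Ricci form $\varrho=iR_{\alpha\bar\beta}\theta^\alpha\wedge\theta^{\bar\beta}$ is not identically zero.* We verify (3.1) directly. By (Q8), $X$ is $M\times(-\infty,0]$ with a vertex added. Its second coordinate $\tau$ satisfies $\mathbb J\partial_\tau=T$ and $dd^c(2\tau)=d\theta$. It suffices to consider $m$-canonical forms with $L_T\zeta=imq\zeta$ and $q\in\mathbb R$, since these generate all the others.

For such a form,
$$|\zeta|^{2/m}=e^{2q\tau+g}\,d\tau\wedge dV_\theta,$$
where $g$ is a $T$-invariant integrable function on $M$ that is bounded above. The Ricci form of $d\tau\wedge dV_\theta$ is $\varrho$. So $q\,d\theta+dd^cg-\varrho$ is a positive basic current.

Fix $C$ with $C\,d\theta>\varrho$ on $\xi$. Multiply the current by $\theta\wedge(C\,d\theta-\varrho)\wedge(d\theta)^{n-2}$ and integrate over $M$. The term containing $g$ vanishes by Stokes' theorem. Since $\varrho$ is trace-free, we get
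$$0\le Cq\int_MdV_\theta-\frac1{n(n-1)}\int_M|R_{\alpha\bar\beta}|^2dV_\theta.$$
Thus $q\ge q_0>0$, with $q_0$ independent of $m$ and $\zeta$. In particular $e^{-q_0\tau}|\zeta|^{2/m}$ is integrable on $X$.

The homogeneous coordinates of the cone vanish on $E$ and have no common zero on $M$. Hence $\tau\le c\ell+C$ for some $c>0$. So $e^{-cq_0\ell}|\zeta|^{2/m}$ is integrable, which gives $\operatorname{ld}_i(\zeta)>cq_0$. Lemma 3.3 now gives (a).

The only remaining case is (b). This completes the proof of Theorem 1.1. ∎

## 4. Proofs of Theorem 1.2 and Corollary 1.3

Let $X'\to X$ be a small klt modification, and let $F\subset X'$ be the preimage of the singular set of $X$ (possibly empty). Then $\dim_{\mathbb R}F\le2n-2$. Put $X_0=X_{\rm reg}=X'\setminus F$ and $\Gamma=\pi_1(M)$.

The strictly plurisubharmonic function $\phi:X_0\to(-\infty,0]$ is proper, and has no critical points near $E$ or $M$. Perturb it on a compact set to a Morse function. Its indices are at most $n+1$. Up to homotopy, this has two consequences.

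(i) For large $L$, the space $X_0$ is obtained from $\{\phi\le-L\}$ by attaching cells of dimension at most $n+1$.

(ii) The space $X_0$ is obtained from $M$ by attaching cells of dimension at least $n+1\ge3$. Hence $\pi_1(X_0)=\Gamma$.

We also have the following local property.

(iii) Every point of $X'$ has a small neighborhood $B$ such that $B\setminus F$ is connected and has finite fundamental group.

Indeed, $\pi_1(B_{\rm reg})$ is finite by (Q6). Removing $F$, which has complex codimension at least two, from the manifold $B_{\rm reg}$ does not change this group.

### 4.1. Proof of Theorem 1.2 (1)

By (iii), the universal cover of $X_0$ restricts over each $B\setminus F$ to a disjoint union of finite covers. By the Grauert–Remmert theorem, each of these extends uniquely to a normal branched cover of $B$. We obtain a space $\tilde X'$ on which $\Gamma$ acts properly, with finite stabilizers and with quotient $X'$.

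Finite groups are rationally acyclic. So the projection $\tilde X'\times_\Gamma E\Gamma\to X'$ is an isomorphism on rational cohomology. Over $X_0$ it is a homotopy equivalence, and there the other projection to $B\Gamma$ is the classifying map. Hence, for $\gamma\in H^k(\Gamma;\mathbb Q)$, the pullback $\gamma_0\in H^k(X_0;\mathbb Q)$ extends over $X'$. It therefore extends over a resolution of $X$ that dominates $X'$.

Let $k\ge n+2$. By (Q7), $\gamma_0$ vanishes on punctured neighborhoods of the singular points, and thus on $\{\phi\le-L\}$ for large $L$. By (i), restriction from $X_0$ to this set is injective in degree $k$. So $\gamma_0=0$, and its restriction to $M$ is zero. (This last use of (Q7) follows Popescu-Pampu [PP].) ∎

### 4.2. Proof of Theorem 1.2 (2)

Put $d=\max\{n+1,2n-2\}$. Triangulate $X'$ so that $F$ is a full subcomplex and every open vertex star lies in a set $B$ as in (iii). Let $\lambda:X'\to[0,1]$ be the simplicial function equal to $0$ on the vertices of $F$ and to $1$ on all other vertices. Put $R=\{\lambda\le1/2\}$.

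Choose $L$ with $\{\phi\le-L\}\subset R$. By (i) and cellular approximation, the inclusion of $M$ is homotopic within $X_0$ to a map into the union of $R\setminus F$ and the $(n+1)$-skeleton. Next, slide points along the segments that join $F$ to $\{\lambda=1\}$ within each simplex, replacing $\lambda$ by
$$(1-t)\lambda+t\max(2\lambda-1,0).$$
This deformation preserves every closed simplex. It keeps $X_0$ inside $X_0$ for $t<1$, and it sends $R$ into $F$ at $t=1$.

Altogether we obtain a homotopy $H_t:M\to X'$ from the inclusion such that $H_t(M)\subset X_0$ for $t<1$, and $H_1(M)$ lies in the $d$-skeleton.

The preimages under $H_1$ of the open vertex stars cover $M$ with multiplicity at most $d+1$. Shrink them to compact polyhedra whose interiors still cover $M$. Let $P$ be a component of one of these polyhedra. For $t<1$ close to $1$, the set $H_t(P)$ lies in some $B\setminus F$. By (ii) and (iii), $\pi_1(P)$ has finite image in $\Gamma$.

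The components of the preimages of the sets $P$ in $\tilde M$ are therefore compact. They fall into finitely many $\Gamma$-orbits, so their diameters are uniformly bounded. Their interiors cover $\tilde M$ with multiplicity at most $d+1$. A partition of unity maps $\tilde M$ to the nerve of this cover, which has dimension at most $d$, and the fibers are uniformly bounded. ∎

### 4.3. Proof of Corollary 1.3

Since $W\ge0$, we have $\mathcal Y\ge0$. Theorem 1.2 (1) with $k=2n+1$ excludes (a), so (b) holds. Thus $\mathcal Y=0$, which forces $W\equiv0$. A scalar-flat contact form is unique up to a constant factor. So $\theta$ itself has zero torsion and zero Ricci curvature.

The closure of the Reeb flow is a compact torus of automorphisms. Let $K$ be a vector field in its Lie algebra. Its horizontal part is a Killing field of the Ricci-flat transverse metric, and is parallel by Bochner's formula. This horizontal part vanishes at a maximum point of $\theta(K)$, and hence everywhere. So the torus is a circle. The quotient $S$ is a compact Ricci-flat orbifold of real dimension $2n$, and there is an exact sequence
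$$\mathbb Z\to\Gamma\to\pi_1^{\rm orb}(S)\to1.$$

By (Q9), the universal orbifold cover of $S$ splits as $\mathbb R^r\times S'$, and $\pi_1^{\rm orb}(S)$ is virtually $\mathbb Z^r$. Hence $H_k(\Gamma;\mathbb Q)=0$ for $k>r+1$. Since $M$ is rationally essential, $r=2n$. So $S$ is flat, and the full pseudohermitian curvature vanishes. A complete, simply connected pseudohermitian manifold with zero curvature and torsion is $H_n$. ∎

## 5. Proof of Corollary 1.4

Take a contact form $\hat\theta$ that is flat near $p$, and let $G$ be its Green's function with pole at $p$. Put $N=M\setminus\{p\}$ and $\theta=G^{2/n}\hat\theta$. Then $W=0$. By [CC, §§3.2, 5.1], the end of $N$ is CR equivalent to the exterior of a ball in $H_n$, and on it
$$\theta=u^{2/n}\mathring\theta,\qquad\mathring\Delta_bu=0,\qquad u=1+\mathfrak m|x|^{-2n}+O(|x|^{-2n-1}).$$
Here $|x|$ is the Heisenberg norm. The number $\mathfrak m$ is a positive multiple of the p-mass, and also of the constant term in the expansion of $G$ at $p$.

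### 5.1. Proof for $\mathfrak m\ge0$

Suppose that $\mathfrak m<0$. Choose $R$ and $\varepsilon>0$ with $u<1-2\varepsilon$ on $\{|x|=R\}$. Let $h$ be a smooth concave function that is the identity below $1-2\varepsilon$ and is constant above $1-\varepsilon$. Replace $u$ by $h(u)$ on $\{|x|\ge R\}$. Then
$$\mathring\Delta_bh(u)=-h''(u)|\nabla_bu|^2\ge0.$$
This is not identically zero, by the strong maximum principle. So the new contact form has $W\ge0$ and $W\not\equiv0$, and near infinity it is a constant multiple of $\mathring\theta$.

Choose a lattice $\Lambda\subset H_n$ such that a sufficiently large ball embeds in $\Lambda\backslash H_n$. Replace that ball by the corresponding compact part of $N$. The resulting closed manifold maps with degree one to the aspherical manifold $\Lambda\backslash H_n$. It has $W\ge0$ and $W\not\equiv0$, which contradicts Corollary 1.3.

### 5.2. The case $\mathfrak m=0$

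Let $f$ be a standard cutoff that equals $1$ on the compact part of $N$ bounded by $\{|x|=R\}$ and vanishes for $|x|\ge2R$. Lemma 3.4 applies to $\theta$ and $f$, since it involves $\theta$ only near $\operatorname{supp}f$. We have $|A|=O(|x|^{-2n-2})$, so the error term in (3.9) is $O(R^{-2})$.

Let $G_t$ be the Green's function of $(J_t,\hat\theta)$, and let $W_t$ be the scalar curvature of $(J_t,\theta)$. Green's formula gives
$$16\,(G_t-G)(p)=-\int_N\frac{G_t}{G}\,W_t\,dV_\theta=-t\int_N\dot W\,dV_\theta+o(t).$$
If $A\not\equiv0$, then for large $R$ and small $t>0$ the mass of $J_t$ is negative. This contradicts Section 5.1, since $\mathcal Y>0$ is an open condition. So $A\equiv0$.

The Reeb field $T$ is thus an infinitesimal CR automorphism of the simply connected end. It belongs to $\mathfrak{su}(n+1,1)$, so $u^{-2/n}=\mathring\theta(T)$ is a polynomial. This polynomial tends to $1$ at infinity, and hence $u\equiv1$.

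We can now glue $N$ into a nilmanifold without changing $\theta$. By Corollary 1.3, $N$ is flat, so it is covered by $H_n$. Every lift of the end is the image of the exterior of a ball under a rigid motion. Any two such sets meet, so the covering is trivial. The isomorphism $N\cong H_n$ is a rigid motion on the end. It therefore extends to a CR equivalence of $M$ with the sphere.

For the last assertion of the corollary, let $M$ be different from the standard sphere. We have $\mathcal Y(M,J)<\mathcal Y(S^{2n+1})$ in each of the following cases:

- if $\mathcal Y\le0$, trivially;
- if $M$ is not spherical, by [JL2];
- if $M$ is spherical and $\mathcal Y>0$, by the positivity of the mass and the test function estimate [CC, Theorem 5.1].

By [JL1] the infimum is then attained. It is also attained on the sphere. ∎

## 6. Examples

**Example 1** ($T^{n+1}\times S^n$). In $\mathbb C^{n+1}/\mathbb Z^{n+1}$, let $\rho=|\operatorname{Im}z|^2-1$ and $M=\{\rho=0\}$. Then $w=2|\operatorname{Im}z|^2$ and $w-\rho=\rho+2$. By (Q2), $R_{\alpha\bar\beta}=\frac n2h_{\alpha\bar\beta}$, so $W>0$. The top class of the torus pulls back nontrivially to $M$, and for $n\geq2$ the universal cover has macroscopic dimension $n+1$. So Theorem 1.2 (1) is sharp for all $n\geq2$, and (2) is sharp for $n=2,3$. For $n=1$ we get $W>0$ on $T^3$, so Corollary 1.3 fails in dimension three.

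**Example 2** (sphere bundles). Let $S$ be any projective manifold with $1\le\dim_{\mathbb C}S\le n-1$. Let $L$ be a positive Hermitian line bundle on $S$, and put $r=n+1-\dim_{\mathbb C}S\ge2$. The unit sphere bundle $M$ of $(L^{-k})^{\oplus r}$ is a Sasakian circle bundle over $\mathbb{CP}^{r-1}\times S$. Its curvature is
$$W=r(r-1)+O(1/k),$$
which is positive for large $k$. The filling $X$ is obtained from the ball bundle $X'$ by contracting the zero section. So every such $S$ occurs as the exceptional set in (a). For large $k$, the canonical bundle of $X'$ is ample on $S$, so $X$ is not $\mathbb Q$-Gorenstein.

If $S$ is an abelian variety of dimension $n-1$, then $\tilde M\cong S^3\times\mathbb R^{2n-2}$. By Lebesgue's covering theorem its macroscopic dimension is $2n-2$. So Theorem 1.2 (2) is sharp for $n\ge3$.

**Example 3** (excluded manifolds). The circle bundle of a negative line bundle over an aspherical projective manifold of complex dimension at least two is an aspherical CR manifold. By Corollary 1.3, no CR structure on the underlying smooth manifold has $\mathcal Y>0$, whatever its contact structure. The same holds after taking a connected sum with any closed oriented manifold. Over an abelian variety we get a Heisenberg nilmanifold, which shows that case (b) of Theorem 1.1 cannot be omitted.

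## 7. Appendix: Conventions and quoted results

The pseudohermitian conventions are those of [CC]. Thus $d\theta=ih_{\alpha\bar\beta}\theta^\alpha\wedge\theta^{\bar\beta}$, $W=R_\alpha{}^\alpha$, and $T$ is the Reeb field. The sublaplacian $\Delta_b$ is a nonnegative operator. The CR invariant sublaplacian is $L_b=(2+\frac2n)\Delta_b+W$, and the contact form $u^{2/n}\theta$ has scalar curvature $u^{-1-2/n}L_bu$. The first eigenvalue of $L_b$ has the same sign as $\mathcal Y$. Green's functions satisfy $L_bG=16\delta_p$.

For an integrable variation $\dot J=2\mathcal E$ with $\theta$ fixed, one has ([ACMY]; see also [CC, §3.1])
$$\int\dot W\,dV_\theta=-2n\operatorname{Re}\int A^{\alpha\gamma}\mathcal E_{\alpha\gamma}\,dV_\theta.\tag{7.1}$$

We put $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$. The Ricci form of a volume form is $-dd^c\log$ of its density in holomorphic coordinates.

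**(Q1)** [BdM, HL, Oh]. A closed CR manifold of dimension at least five is the boundary of a compact set $X=\{\rho_0\le0\}$ in a normal Stein space $X^+$. Here $\rho_0$ is smooth and strictly plurisubharmonic, and $d\rho_0\ne0$ on the boundary. The space $X$ is unique. It has finitely many singular points, all of them interior.

**(Q2)** [LL]. Let $\rho$ be a local defining function of a strictly pseudoconvex hypersurface, and let $\theta=d^c\rho$. Put
$$\mathcal J(\rho)=-\det\begin{pmatrix}\rho&\rho_{\bar j}\\\rho_i&\rho_{i\bar j}\end{pmatrix}.$$
The pseudohermitian Ricci form is the restriction to $\xi$ of
$$-dd^c\log\mathcal J(\rho)+(n+1)\frac{\det(\rho_{i\bar j})}{\mathcal J(\rho)}\,dd^c\rho.$$

**(Q3)** [GL, Theorem 1.1]. On a compact Hermitian manifold of dimension $n+1\ge2$ with smooth boundary, consider the equation $(\gamma+dd^cu)^{n+1}=\Psi(\cdot,u)$ with $u=0$ on the boundary. Here $\gamma$ is a smooth real $(1,1)$-form and $\Psi$ is a smooth positive family of volume forms. Suppose there is a smooth subsolution $\underline u$ with $\gamma+dd^c\underline u>0$ and zero boundary values. Then there is a solution, smooth up to the boundary, with $\gamma+dd^cu>0$.

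**(Q4)** (Chern–Levine–Nirenberg inequality [De, Ch. III, §3].) Let $K$ be a compact subset of a domain $\Omega$. Let $v$ be plurisubharmonic, and let $u_1,\dots,u_q$ be bounded and plurisubharmonic. The mass of $v\,dd^cu_1\wedge\dots\wedge dd^cu_q$ on $K$ is at most $C_{K,\Omega}\|v\|_{L^1(\Omega)}\prod\|u_i\|_{L^\infty(\Omega)}$.

**(Q5)** [BCHM, Theorem 1.2]. Let $(Y,\Delta)$ be a klt pair with rational coefficients, and let $\pi:Y\to X$ be a projective birational morphism of quasi-projective varieties. Then
$$X'=\operatorname{Proj}_X\bigoplus_m\pi_*\mathcal O(\lfloor m(K_Y+\Delta)\rfloor)$$
is a normal variety, projective over $X$. The birational map $Y\dashrightarrow X'$ extracts no divisor. The image pair $(X',\Delta')$ is klt, and $K_{X'}+\Delta'$ is ample over $X$.

**(Q6)** [Br, Theorem 1]. The smooth locus of a small ball neighborhood of a klt singularity has finite fundamental group.

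**(Q7)** [GM]; see also [PP]. Take a resolution of a conical neighborhood of an isolated singularity of dimension $n+1$. The restriction of rational cohomology from the resolution to the link is zero in degrees at least $n+1$.

**(Q8)** [vC]. The cone over a closed Sasakian manifold, with its vertex added, is a normal affine variety. The complexification of the closure of the Reeb flow acts algebraically on it. Its coordinate ring is generated by homogeneous functions of positive weight.

**(Q9)** [BZ]. The universal orbifold cover of a compact Riemannian orbifold with nonnegative Ricci curvature is an isometric product $\mathbb R^r\times S'$ with $S'$ compact. The orbifold fundamental group is virtually $\mathbb Z^r$.

## References

[ACMY] C. Afeltra, J.-H. Cheng, A. Malchiodi and P. Yang, *On the variation of the Einstein–Hilbert action in pseudohermitian geometry*, J. Reine Angew. Math. (2024).

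[Ar] M. Artin, *Algebraic approximation of structures over complete local rings*, Publ. Math. IHÉS 36 (1969).

[BB] R. Berman and B. Berndtsson, *Convexity of the K-energy on the space of Kähler metrics and uniqueness of extremal metrics*, J. Amer. Math. Soc. 30 (2017).

[BCHM] C. Birkar, P. Cascini, C. Hacon and J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[BdM] L. Boutet de Monvel, *Intégration des équations de Cauchy–Riemann induites formelles*, Séminaire Goulaouic–Lions–Schwartz 1974–1975.

[Br] L. Braun, *The local fundamental group of a Kawamata log terminal singularity is finite*, Invent. Math. 226 (2021).

[BZ] J. Borzellino and S.-H. Zhu, *The splitting theorem for orbifolds*, Illinois J. Math. 38 (1994).

[CC] J.-H. Cheng and H.-L. Chiu, *Positive mass theorem and the CR Yamabe equation on 5-dimensional contact spin manifolds*, arXiv:2107.04209.

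[CCY] J.-H. Cheng, H.-L. Chiu and P. Yang, *Uniformization of spherical CR manifolds*, Adv. Math. 255 (2014).

[Ch] J.-H. Cheng, *Positive mass theorem and the Yamabe equation on CR manifolds*, arXiv:2606.19801.

[CL] O. Chodosh and C. Li, *Generalized soap bubbles and the topology of manifolds with positive scalar curvature*, Ann. of Math. 199 (2024).

[CY] J. Case and P. Yang, *A CR invariant sphere theorem*, arXiv:2204.02333.

[De] J.-P. Demailly, *Complex Analytic and Differential Geometry*.

[GL] B. Guan and Q. Li, *Complex Monge–Ampère equations and totally real submanifolds*, Adv. Math. 225 (2010).

[GM] M. Goresky and R. MacPherson, *On the topology of complex algebraic maps*, Lecture Notes in Math. 961 (1982).

[Gr] M. Gromov, *Positive curvature, macroscopic dimension, spectral gaps and higher signatures*, Progr. Math. 132 (1996).

[HL] F. R. Harvey and H. B. Lawson, *On boundaries of complex analytic varieties, I*, Ann. of Math. 102 (1975).

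[HW] G. Heier and B. Wong, *Scalar curvature and uniruledness on projective manifolds*, Comm. Anal. Geom. 20 (2012).

[JL1] D. Jerison and J. M. Lee, *The Yamabe problem on CR manifolds*, J. Differential Geom. 25 (1987).

[JL2] D. Jerison and J. M. Lee, *Intrinsic CR normal coordinates and the CR Yamabe problem*, J. Differential Geom. 29 (1989).

[LL] S.-Y. Li and H.-S. Luk, *An explicit formula for the Webster pseudo-Ricci curvature on real hypersurfaces and its application for characterizing balls in $\mathbb C^n$*, Comm. Anal. Geom. 14 (2006).

[LLS] A. Lahdili, E. Legendre and C. Scarpa, *The CR Yamabe invariant and constant scalar curvature Sasaki metrics*, arXiv:2509.00743.

[Lo] J. Lohkamp, *Scalar curvature and hammocks*, Math. Ann. 313 (1999).

[OA1] OpenAI, *Positive scalar curvature forces rational inessentiality*, preprint (2026), github.com/openai/math.

[OA2] OpenAI, *Positive scalar curvature and uniform codimension-two width*, preprint (2026), github.com/openai/math.

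[Oh] T. Ohsawa, *Global realization of strongly pseudoconvex CR manifolds*, Publ. RIMS 20 (1984).

[PP] P. Popescu-Pampu, *On the cohomology rings of holomorphically fillable manifolds*, Contemp. Math. 475 (2008).

[ST] C. Sung and Y. Takeuchi, *CR Yamabe constant and inequivalent CR structures*, arXiv:2210.16443.

[vC] C. van Coevering, *Examples of asymptotically conical Ricci-flat Kähler manifolds*, Math. Z. 267 (2011).
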